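\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\hg}{\hat{\gamma}}
\newcommand{\hn}{\hat{\nu}}

\begin{document}

\title[Continuity of Lyapunov exponents]{Lyapunov exponents of two-dimensional fiber-bunched cocycles over an accessible partially hyperbolic map are continuous}
\author{Claude}
\date{Autonomous unpublished manuscript}

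\keywords{Lyapunov exponents, partial hyperbolicity, linear cocycles, holonomies}
\subjclass[2020]{Primary: 37H15, 37D30; Secondary: 37D25}

\begin{abstract}
Let $f$ be a volume preserving, accessible and center-bunched partially hyperbolic $C^2$ diffeomorphism. We prove that the Lyapunov exponents of two-dimensional fiber-bunched H\"older cocycles over $f$ depend continuously on the cocycle, as conjectured by Backes, Poletti and S\'anchez. Continuity persists when $f$ is perturbed as well. In particular, if the center bundle has dimension two, then $f$ is a $C^2$ continuity point of the center Lyapunov exponents. This settles two conjectures stated by Liang, Marin and Yang.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{linear cocycle} over an invertible map $f\colon M\to M$ is a family of linear isomorphisms $A(x)\colon E_x\to E_{f(x)}$ between the fibers of a vector bundle. They are composed along orbits:
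\[
A^n(x)=A(f^{n-1}(x))\cdots A(f(x))A(x).
\]
Two kinds of examples concern us: functions from $M$ to a group of matrices, and restrictions of $Df$ to an invariant subbundle. The exponential growth rates of $A^n(x)$ are the \emph{Lyapunov exponents}. We study how they respond to a perturbation of $A$ and of $f$.

Without further structure they respond badly. Bochi \cite{Bo1} showed that a continuous $SL(2,\R)$ cocycle over an aperiodic ergodic system is either uniformly hyperbolic or a uniform limit of cocycles with zero exponents. On the other hand, Bocker and Viana \cite{BV} proved continuity for random products of $2\times2$ matrices, and Avila, Eskin and Viana \cite{AEV} did so in every dimension. Backes, Brown and Butler \cite{BBB} proved continuity for two-dimensional fiber-bunched cocycles over a hyperbolic system, for measures with local product structure.

Less is known over a partially hyperbolic map. Suppose that it preserves volume and is accessible and center-bunched. Building on work of Avila, Santamaria and Viana \cite{ASV}, Liang, Marin and Yang \cite{LMY1} proved continuity on an open and dense set of two-dimensional fiber-bunched cocycles. Backes, Poletti and S\'anchez \cite{BPS} proved that a fiber-bunched $SL(2,\R)$ cocycle with a positive exponent is never a limit of cocycles with zero exponents. They conjectured that the exponents are continuous at every fiber-bunched cocycle \cite[Conjecture~2.1]{BPS}. We prove this conjecture, and we allow the base map to vary. Definitions are given in Section~\ref{sec:statements}.

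\begin{theorem}
Let $f$ be a volume preserving, accessible and center-bunched partially hyperbolic $C^2$ diffeomorphism, and let $A$ be a fiber-bunched H\"older cocycle with values in $GL(2,\R)$ or $GL(2,\mathbb{C})$. Then the Lyapunov exponents are continuous at the pair $(f,A)$.
\end{theorem}

The same question arises for the derivative of $f$ along a two-dimensional center bundle. Under additional pinching and bunching conditions, and assuming that $f$ is symplectic or has a suitable periodic point, an open and dense set of continuity points was found in \cite{LMY1,LMY2}. Conjectures~1 and~2 of \cite{LMY1}, the first of which is due to Viana, assert that every such $f$ is a continuity point. Both follow from our second result, which needs none of the additional assumptions.

\begin{theorem}
Let $f$ be as above, with two-dimensional center bundle. Then the center Lyapunov exponents are continuous at $f$ among volume preserving diffeomorphisms with the $C^2$ topology.
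\end{theorem}

It is known that at a point of discontinuity the cocycle must preserve two transverse continuous line fields $E^+$ and $E^-$; see \cite{AV,LMY1} and the survey \cite{MP}. Over a hyperbolic base, this case is handled in \cite{BV,BBB} by an energy argument that relies on product structure. We argue differently. If the exponent drops, then the perturbed cocycles have many orbit segments along which a vector grows and then returns to its original size, while its direction travels from $E^+$ to $E^-$. Such a segment survives a small change of direction at either end. We can therefore choose it to be statistically typical in two ways at once: along unstable leaves when read forward, and along stable leaves when read backward. This forces the base points seen while the direction lies between $E^+$ and $E^-$ to have, in the limit, an absolutely continuous distribution. But orbits that are typical for volume carry directions from $E^-$ to $E^+$, which is the opposite way.

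The absolute continuity step (Proposition~\ref{p:ac}) adapts to measures the julienne method that Burns and Wilkinson \cite{BW}, following Pugh and Shub, used for sets. Its main estimate is a finite-time form of the regularity of holonomies in \cite{PSW}. A related statement for maps that are quasi-isometric along the center is \cite[Proposition~6.7]{CP}. Lemma~\ref{l:count} is modeled on the exponential martingale inequalities of probability theory, as in \cite{Fr}.

\section{Statements}\label{sec:statements}

Throughout, $M$ is a closed connected manifold and $\mu$ is a probability measure given by a smooth volume. We fix a continuous vector bundle $E$ over $M$ with fiber $\K^2$, where $\K=\R$ or $\mathbb{C}$, and a continuous inner product on its fibers. All cocycles are continuous.

\subsection{Lyapunov exponents}
For a cocycle $A$ on $E$ over a diffeomorphism $f$ that preserves $\mu$, set
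\[
\lambda_+(f,A)=\lim_{n\to\infty}\frac1n\int\log\|A^n\|\,d\mu,\qquad
\lambda_-(f,A)=\lim_{n\to\infty}\frac1n\int\log\|(A^n)^{-1}\|^{-1}d\mu .
\]
If $\mu$ is ergodic, these are the almost everywhere values of the two Lyapunov exponents. If moreover $\lambda_+>\lambda_-$, then the Oseledets theorem gives a measurable invariant splitting $E=E^+\oplus E^-$ into lines with exponents $\lambda_+$ and $\lambda_-$; see \cite{V}.

\subsection{Partial hyperbolicity}
We call $f$ \emph{partially hyperbolic} if $Df$ preserves a splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles with the following property. For some smooth Riemannian metric there are positive continuous functions with $\nu,\hn<1$ such that
\[
\|Df(x)v^s\|<\nu(x)<\gamma(x)<\|Df(x)v^c\|<\hg(x)^{-1}<\hn(x)^{-1}<\|Df(x)v^u\|
\]
for all unit vectors $v^*\in E^*_x$. It is \emph{center-bunched} if $\max\{\nu,\hn\}<\gamma\hg$. For $*\in\{s,u\}$, the bundle $E^*$ is tangent to an invariant foliation $\cW^*$. We write $\cW^*(x,R)$ for the closed ball of radius $R$ about $x$ in its leaf. The map is \emph{accessible} if any two points are joined by a path made of finitely many arcs in stable and unstable leaves. A $C^2$ accessible and center-bunched map that preserves $\mu$ is ergodic \cite{BW}.

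We say that $f_k\to f$ \emph{tamely} if the $f_k$ are $C^2$ diffeomorphisms preserving $\mu$, they converge to $f$ in the $C^1$ topology, and their $C^2$ norms are bounded. For large $k$, the map $f_k$ is then partially hyperbolic with the same functions, and we denote its foliations by $\cW^*_k$.

\subsection{Holonomies and fiber-bunched cocycles}
A \emph{cocycle with holonomies} is a cocycle $A$ together with linear isomorphisms $H^*_{xy}\colon E_x\to E_y$, defined for $*\in\{s,u\}$ and $y\in\cW^*(x)$, such that
\[
H^*_{xx}=\id,\qquad H^*_{yz}H^*_{xy}=H^*_{xz},\qquad A(y)H^*_{xy}=H^*_{f(x)f(y)}A(x),
\]
and $H^*_{xy}$ is continuous on the set of pairs with $y\in\cW^*(x,1)$. Cocycles with holonomies $A_k$ over $f_k$ \emph{converge} to $A$ if the following holds. Whenever $v_k\in E_{x_k}$ tends to $v\in E_x$ and $y_k\in\cW^*_k(x_k,1)$ tends to $y$, we have
\[
A_k(x_k)v_k\to A(x)v\qquad\text{and}\qquad H^{*,k}_{x_ky_k}v_k\to H^*_{xy}v .
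\]

An $\alpha$-H\"older map $A\colon M\to GL(2,\K)$ is \emph{fiber-bunched} over $f$ if
\[
\|A(x)\|\,\|A(x)^{-1}\|\max\{\nu(x),\hn(x)\}^\alpha<1\qquad\text{for all }x\in M.
\]

\subsection{Main results}
In the three theorems below, $f$ is a $C^2$ partially hyperbolic, center-bunched and accessible diffeomorphism that preserves $\mu$, and $f_k\to f$ tamely.

\begin{ltheorem}\label{t:A}
If cocycles with holonomies $A_k$ over $f_k$ converge to a cocycle with holonomies $A$ over $f$, then $\lambda_\pm(f_k,A_k)\to\lambda_\pm(f,A)$.
\end{ltheorem}

\begin{ltheorem}\label{t:B}
Let $A\colon M\to GL(2,\K)$ be $\alpha$-H\"older and fiber-bunched over $f$. If $A_k\to A$ uniformly and the $\alpha$-H\"older norms of the $A_k$ are bounded, then $\lambda_\pm(f_k,A_k)\to\lambda_\pm(f,A)$.
\end{ltheorem}

\begin{ltheorem}\label{t:C}
If $\dim E^c=2$, then $\lambda_\pm(f_k,Df_k|E^c_k)\to\lambda_\pm(f,Df|E^c)$.
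\end{ltheorem}

The case $f_k=f$ of Theorem~\ref{t:B} contains the conjecture of \cite{BPS}, and hence the main theorem of that paper, which we do not use. Accessibility cannot be omitted, by \cite[Theorem~B]{BPS}. Theorem~\ref{t:C} fails for the $C^1$ topology, by \cite{Bo2}. Our arguments do not treat fibers of dimension greater than two.

\section{Preliminary results}

Let $f_k$, $f$, $A_k$ and $A$ be as in Theorem~\ref{t:A}. Objects attached to $(f_k,A_k)$ carry the index $k$, and we discard finitely many $k$ whenever convenient.

\subsection{Plaques and accessibility}
Fix $\rho\in(0,1/3)$ so small that the leaf distance is at most twice the distance of $M$ on all stable and unstable balls of radius $3\rho$. We call $\cW^*(x,\rho)$ a \emph{plaque}, and let $\sigma^*_x$ be the leaf volume restricted to it. We use four standard facts.

\begin{itemize}
\item[(P1)] There is $\kappa<1$ such that $f_k$ contracts stable leaves, and $f_k^{-1}$ contracts unstable leaves, by the factor $\kappa$. The same holds for $f$.
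\item[(P2)] Plaques depend continuously, in the $C^1$ topology, on the point and on the map \cite{HPS}. Thus $\sigma^*_x$ and $\sigma^*_{k,x}$ are weakly continuous in $x$, and $\sigma^*_{k,x_k}\to\sigma^*_x$ if $x_k\to x$.
\item[(P3)] There is $K_0$ such that, for $f$ and for every $f_k$, all Borel functions $G\ge0$ satisfy
\[
\iint G(x,y)\,d\sigma^*_x(y)\,d\mu(x)\le K_0\iint G(y,x)\,d\sigma^*_x(y)\,d\mu(x).
\]
\item[(P4)] For every $\rho'>0$ there is $n_0$ such that any two points are the ends of a chain $y_0,\dots,y_{n_0}$ with $y_{i+1}\in\cW^s(y_i,\rho')\cup\cW^u(y_i,\rho')$ \cite[Lemma~4.5]{W}.
\end{itemize}

Property (P3) is a form of absolute continuity of the foliations. In an unstable foliation box, the conditional measures of $\mu$ have densities whose ratio at $y$ and $x$ is $\prod_{j\ge1}J(f^{-j}x)/J(f^{-j}y)$, where $J=|\det Df|E^u|$; see \cite{PS}. The bound on the $C^2$ norms bounds this ratio on plaques, uniformly in $k$. Fubini's theorem then gives (P3).

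Let $c>0$. A nonempty compact set $X$ and an open set $Y$ form a \emph{$c$-pair along $\cW^*$} if
\[
\sup_{x\in M}\sigma^*_x(X)<c\inf_{x\in X}\sigma^*_x(Y).
\]
Likewise, two Lipschitz functions $\varphi,\varphi'\colon M\to[0,1]$ form a $c$-pair if
\[
\sup_{x\in M}\sigma^*_x(\varphi)<c\inf_{x\in\supp\varphi}\sigma^*_x(\varphi').
\]
By (P2), a $c$-pair of functions for $f$ is also one for $f_k$ when $k$ is large. Fix a countable family $\mathcal D$ of Lipschitz functions $M\to[0,1]$ with the following property: whenever a compact set lies in an open set, some member of $\mathcal D$ equals $1$ on the former and is supported in the latter.

\begin{lemma}\label{l:pairs}
If $(X,Y)$ is a $c$-pair, then there are $\varphi,\varphi'\in\mathcal D$ with $\one_X\le\varphi$ and $\varphi'\le\one_Y$ that form a $c'$-pair for some rational $c'<c$.
\end{lemma}

\begin{proof}
Choose $a>\sup_M\sigma^*_x(X)$, $a'<\inf_X\sigma^*_x(Y)$ and a rational $c'<c$ with $a<c'a'$. Let $X_j$ be the closed $1/j$-neighborhood of $X$, and let $Y_j=\{y:d(y,M\setminus Y)>1/j\}$. By (P2), the mass $\sigma^*_x$ of a compact set is upper semicontinuous in $x$, and that of an open set is lower semicontinuous. By compactness, for large $j$ we have $\sigma^*_x(X_j)<a$ for all $x\in M$ and $\sigma^*_x(Y_j)>a'$ for all $x\in X_j$. Take $\varphi$ equal to $1$ on $X$ and supported in $X_j$. Take $\varphi'$ equal to $1$ on $\overline{Y_j}$ and supported in $Y$.
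\end{proof}

\subsection{A criterion for absolute continuity}

\begin{proposition}\label{p:ac}
Let $\omega_1,\omega_2,\dots$ be finite Borel measures on $M$. Suppose there is $K$ such that
\[
\omega_i(X)\le Kc\,\omega_{i+1}(Y)
\]
for all $i$, all $c>0$ and all $c$-pairs $(X,Y)$ along $\cW^s$ or $\cW^u$. Then every $\omega_i$ is absolutely continuous with respect to $\mu$.
\end{proposition}

\begin{proof}
Let $\Theta_i(x)=\limsup_{r\to0}r^{-\dim M}\omega_i(\bar B(x,r))$. We will find $\rho_1>0$ and $C$ such that
\begin{equation}\label{e:density}
\Theta_i(x')\le C\,\Theta_{i+3}(x)\qquad\text{whenever }x'\in\cW^s(x,\rho_1)\cup\cW^u(x,\rho_1).
\end{equation}
This suffices. By Lebesgue differentiation there is a point at which all the $\Theta_i$ are finite. By \eqref{e:density} and (P4), they are then finite everywhere, and this implies absolute continuity \cite[Theorem~2.12]{Mat}.

Replacing $f$ by $f^{-1}$ if necessary, we may assume $x'\in\cW^s(x,\rho_1)$. Below, $C$ denotes constants that do not depend on $x$, $x'$, $r$ or $\rho_1$. We take $\rho_1$ small, and then $r$ small.

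\emph{Notation.} Let $x_j=f^j(x)$ and $x'_j=f^j(x')$. For a function $g$ write $g_j=g(x_0)\cdots g(x_{j-1})$. Increase $\kappa<1$ so that it exceeds the functions
\[
\nu,\qquad \nu/\gamma,\qquad \nu\hg,\qquad \hn/\hg,\qquad \nu/(\gamma\hg).
\]
The inequalities that define partial hyperbolicity are strict. So the rates $\nu(x_j)$, $\hg(x_j)$ and $\hn(x_j)$ remain valid on a ball of fixed radius about $x_j$. Increasing $\kappa$ again, we also have $\|Df|E^c\|\le\kappa/\hg(x_j)$ on that ball. For a tangent vector $v$, let $|v|$ be the largest norm of its components in $E^s$, $E^c$ and $E^u$.

Let $n$ be the least integer with $\nu_n/\gamma_n\le r$, and put $r_j=r/\hg_j$ for $0\le j\le n$. By minimality, $r\le C\nu_j/\gamma_j$ for these $j$. Hence $r_j\le C\kappa^j$. Also $r_j\le C^jr$, so $\max_jr_j\to0$ as $r\to0$. Define
\[
D(p,R)=\{y:\ d(f^jy,f^jp)\le Rr_j\text{ for }0\le j\le n\},\qquad V=r_n^{\dim E^u}/J_n .
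\]
Fix $R$ and let $y\in D(x,R)\cup D(x',R)$. Then $d(f^jy,x_j)=O(\kappa^j)$ for $j\le n$. Since $J$ is H\"older, the unstable Jacobian of $f^n$ at $y$ is within a bounded factor of $J_n$.

We claim that there are constants $R$ and $R'$ for which:
\begin{itemize}
\item[(i)] $\sigma^u_z(D(x',R))\ge V/C$ for all $z\in\bar B(x',r)$;
\item[(ii)] $\sigma^s_z(D(x,R'))\ge r^{\dim E^s}/C$ for all $z\in D(x',R+1)$;
\item[(iii)] $\sigma^u_z(D(x,R'+1))\le CV$ for all $z\in M$.
\end{itemize}
Grant this. A ball of radius $t$ has $\sigma^*_z$-measure at most $Ct^{\dim E^*}$, and $D(p,R)\subset\bar B(p,Rr)$. So we have the following three pairs:
\begin{align*}
&\big(\bar B(x',r),\ \inter D(x',R+1)\big)&&\text{along }\cW^u,\text{ with }c=Cr^{\dim E^u}/V,\\
&\big(D(x',R+1),\ \inter D(x,R'+1)\big)&&\text{along }\cW^s,\text{ with }c=C,\\
&\big(D(x,R'+1),\ B(x,(R'+3)r)\big)&&\text{along }\cW^u,\text{ with }c=CV/r^{\dim E^u}.
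\end{align*}
Applying the hypothesis to each in turn gives $\omega_i(\bar B(x',r))\le C\omega_{i+3}(\bar B(x,(R'+3)r))$, and \eqref{e:density} follows.

\emph{Proof of (i).} Let $\Sigma_j$ be the image under $\exp_{x'_j}$ of a small ball in $E^s\oplus E^c$. Unstable plaques are uniformly transverse to these discs. So $\cW^u(z,Cr)$ meets $\Sigma_0$ at a point $w_0=\exp(v_0)$ with $|v_0|\le C_1r$, for some constant $C_1$. Suppose that $w_j=\exp(v_j)\in\Sigma_j$ and $|v_j|\le C_1r_j$. Then $f(w_j)$ is within $Cr_j^2$ of $\exp(Df\,v_j)\in\Sigma_{j+1}$. Hence $\cW^u(f(w_j),Cr_j^2)$ meets $\Sigma_{j+1}$ at a point $w_{j+1}=\exp(v_{j+1})$ with
\[
|v_{j+1}|\le\kappa C_1r_{j+1}+Cr_j^2\le C_1r_{j+1}.
\]
This defines $w_0,\dots,w_n$. Let $y\in f^{-n}(\cW^u(w_n,r_n))$, and let $d_j$ be the leaf distance from $f^jy$ to $w_j$. Then $d_n\le r_n$ and $d_j\le\hn(x_j)(d_{j+1}+r_{j+1})$. Since $\hn(x_j)r_{j+1}\le\kappa r_j$, backward induction gives $d_j\le r_j/(1-\kappa)$. Thus $f^{-n}(\cW^u(w_n,r_n))$ lies in $D(x',R)\cap\cW^u(z,\rho)$ for a suitable constant $R$. Its volume is at least $V/C$.

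\emph{Proof of (ii).} Let $y\in\cW^s(z,C\rho_1)$ be the point where the stable plaque of $z$ meets the local disc $\exp_x(E^c_x\oplus E^u_x)$. In the exponential charts at $x_j$ and $x_{j+1}$, the map $f$ becomes a map $\tilde f_j$ with $\tilde f_j(0)=0$ and bounded $C^2$ norm. Let $p_j$, $z_j$ and $y_j$ be the coordinates of $x'_j$, $f^jz$ and $f^jy$. Put
\[
\Delta_j=z_j-p_j,\qquad \Gamma_j=y_j-\Delta_j,\qquad G=\max_{0\le j\le n}|\Gamma_j|/r_j .
\]
Then $|\Delta_j|\le Cr_j$. By contraction along stable leaves, $|p_j|+|\Gamma_j|\le C\rho_1\nu_j$. We have
\begin{align*}
\Gamma_{j+1}&=\big[\tilde f_j(\Delta_j+\Gamma_j)-\tilde f_j(\Delta_j)\big]-\big[\tilde f_j(p_j+\Delta_j)-\tilde f_j(p_j)-\tilde f_j(\Delta_j)\big]\\
&=Df(x_j)\Gamma_j+e_j,
\end{align*}
where the $C^2$ bound gives
\[
|e_j|\le C(|\Delta_j|+|\Gamma_j|)|\Gamma_j|+C|p_j||\Delta_j|\le C(1+\rho_1G)\nu_jr_j .
\]
We solve this recurrence forward for the stable component and backward for the center-unstable component. By the choice of $y$, we have $\Gamma^s_0=-\Delta^s_0$. Also $\nu_jr_l\le\kappa^lr_j$ for $l\le j$. Therefore
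\[
|\Gamma^s_j|\le C\nu_jr+\sum_{l<j}\frac{\nu_j}{\nu_{l+1}}|e_l|\le C(1+\rho_1G)\sum_{l\le j}\nu_jr_l\le C(1+\rho_1G)r_j .
\]
Next, $|\Gamma_n|\le C\nu_n\le C\gamma_nr$ and $\gamma_jr\le r_j$. By center bunching,
\begin{align*}
|\Gamma^{cu}_j|&\le\frac{\gamma_j}{\gamma_n}|\Gamma_n|+\sum_{j\le l<n}\frac{\gamma_j}{\gamma_{l+1}}|e_l|\\
&\le C(1+\rho_1G)\gamma_jr\Big(1+\sum_{l}\frac{\nu_l}{\gamma_l\hg_l}\Big)\le C(1+\rho_1G)r_j .
\end{align*}
So $G\le C(1+\rho_1G)$, and $G\le2C$ if $\rho_1$ is small. It follows that $d(f^jy,x_j)\le Cr_j$. The $j$-th iterate of a point of $\cW^s(y,r)$ is within $\nu_jr\le r_j$ of $f^jy$. Hence $\cW^s(y,r)\subset D(x,R')\cap\cW^s(z,\rho)$ for a suitable constant $R'$, which proves (ii).

\emph{Proof of (iii).} Let $y,y'\in D(x,R'+1)\cap\cW^u(z,\rho)$. By induction on $j\le n$, the points $f^jy$ and $f^jy'$ lie in a common plaque, and so their leaf distance is at most $4(R'+1)r_j$. Thus $f^n$ maps $D(x,R'+1)\cap\cW^u(z,\rho)$ into an unstable ball of radius $Cr_n$. The estimate on the Jacobian gives (iii).
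\end{proof}

\subsection{Lifted leaves and a counting lemma}
Let $P$ be the projective bundle of $E$, and let $F\colon P\to P$ be the map induced by $A$. A function on $M$ is also regarded as a function on $P$. The \emph{lifted leaf} of $z=(x,v)\in P$ is $\{(y,H^*_{xy}v):y\in\cW^*(x)\}$. It inherits a distance from $\cW^*(x)$, and $\sigma^*_x$ lifts to a measure $\sigma^*_z$ on it.

A measurable section $\xi$ of $P$ is \emph{essentially $*$-invariant} if there is a set of full measure such that $H^*_{xy}\xi(x)=\xi(y)$ for all $x,y$ in that set that lie in one leaf of $\cW^*$.

\begin{proposition}[{\cite[Theorem~D]{ASV}}]\label{p:ASV}
A section that is essentially $s$-invariant and essentially $u$-invariant agrees almost everywhere with a continuous section that is invariant under all the holonomies.
\end{proposition}

The next lemma is stated for $F$ and $\cW^u$. It holds with the same constants for each $F_k$, and for $\cW^s$ if $F$ is replaced by $F^{-1}$.

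\begin{lemma}\label{l:count}
Let $m=\int m_x\,d\mu(x)$ be a probability measure on $P$ such that
\begin{equation}\label{e:quasi}
(H^u_{xy})_*m_x\le K_1m_y\qquad\text{for all }x\in M\text{ and }y\in\cW^u(x,\rho).
\end{equation}
Put $K_*=K_0K_1$.
\begin{itemize}
\item[(a)] For $n\ge0$, the measure $m'=F^n_*m$ satisfies, for all Borel functions $G\ge0$,
\begin{equation}\label{e:transport}
\iint G(z,z')\,d\sigma^u_z(z')\,dm'(z)\le K_*\iint G(z',z)\,d\sigma^u_z(z')\,dm'(z).
\end{equation}
\item[(b)] Let $(\varphi,\varphi')$ be a $c$-pair along $\cW^u$. Let $S\subset P$ be compact, and let $S'$ be its closed $3\rho$-neighborhood along lifted unstable leaves. Given $\varepsilon>0$, there is $t$ such that all $z$ outside a set of $m$-measure at most $\varepsilon$ satisfy
\[
\sum_{n=0}^T(\varphi\one_S)(F^nz)\le16K_*c\sum_{n=0}^T(\varphi'\one_{S'})(F^nz)+t\qquad\text{for all }T\ge0 .
\]
The number $t$ depends only on $\varepsilon,c,\varphi,\varphi',K_*,\kappa$ and $\rho$.
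\end{itemize}
\end{lemma}

\begin{proof}
Property \eqref{e:quasi} passes from $m$ to $F_*m$, because the holonomies are equivariant and $f^{-1}$ maps unstable plaques into plaques. So it suffices to prove (a) for $n=0$. By \eqref{e:quasi},
\[
\int G\big((x,v),(y,H^u_{xy}v)\big)\,dm_x(v)\le K_1\int G\big((x,H^u_{yx}w),(y,w)\big)\,dm_y(w).
\]
Integrate this against $d\sigma^u_x(y)\,d\mu(x)$ and apply (P3) to the right side. This gives (a).

For (b), let $d_S(z)\in[0,\infty]$ be the distance from $z$ to $S$ along its lifted unstable leaf. This function is lower semicontinuous, and hence Borel. Put
\[
g=\varphi\cdot(1-d_S/\rho)^+,\qquad g'=\varphi'\cdot\min\{1,(3-d_S/\rho)^+\},\qquad h=g-16K_*c\,g'.
\]
Then $g\ge\varphi\one_S$ and $g'\le\varphi'\one_{S'}$. The function $h$ is Lipschitz along lifted leaves, with a constant that does not depend on $S$. Define
\[
D_n=\exp\Big(\theta\sum_{j=1}^nh\circ F^{-j}\Big),\qquad m^n=F^n_*m .
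\]
Choose $\theta\in(0,1]$ with $16\theta K_*c\le1$, and so small that $D_n(z')\le2D_n(z)$ for all $n$ and all $z'$ in the lifted plaque of $z$. This is possible by (P1).

If $g(z)>0$, then $g'=\varphi'$ on the lifted plaque of $z$. So \eqref{e:transport}, applied to $G(z,z')=D_n(z)g(z)g'(z')$, yields
\[
\inf_{x\in\supp\varphi}\sigma^u_x(\varphi')\int D_ng\,dm^n\le2K_*\sup_{x\in M}\sigma^u_x(\varphi)\int D_ng'\,dm^n .
\]
Thus $a_n:=\int D_ng\,dm^n\le2K_*c\int D_ng'\,dm^n$. For $s,s'\in[0,1]$ we have $e^{s-s'}\le1+2s-s'/2$. Therefore
\[
\int D_{n+1}\,dm^{n+1}=\int D_ne^{\theta h}\,dm^n\le\int D_n\,dm^n+2\theta a_n-4\theta a_n .
\]
Since $D_0=1$, it follows that $2\theta\sum_na_n\le1$. Moreover, $D_{n+1}\circ F-D_n\le2\theta D_ng$. Hence
\[
\int\sup_{n\ge0}D_n\circ F^n\,dm\le1+2\theta\sum_na_n\le2 .
\]
Now $D_{T+1}\circ F^{T+1}=\exp(\theta\sum_{n=0}^Th\circ F^n)$. Markov's inequality gives (b) with $t=\theta^{-1}\log(2/\varepsilon)$.
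\end{proof}

\subsection{Products of $2\times2$ matrices}
Distances in the fibers of $P$ are angles.

\begin{lemma}\label{l:shadow}
Let $B_0,\dots,B_{T-1}$ be composable linear maps between two-dimensional inner product spaces, with $|\det B_n|=1$ and $\|B_n\|\le e^\Lambda$. Let $v_{n+1}=B_nv_n$ and $w_{n+1}=B_nw_n$ be nonzero vectors, with $\|v_0\|=1$ and $\sum_{n=0}^T\|v_n\|^{-2}\le Q$. If $\tan\angle(v_0,w_0)\le(2Qe^{2\Lambda})^{-1}$, then
\[
\tan\angle(v_n,w_n)\le2Q\tan\angle(v_0,w_0)\qquad\text{for }0\le n\le T .
\]
\end{lemma}

\begin{proof}
We may assume that $v_0$ and $w_0$ are independent. Let $c_n=\cot\angle(v_n,w_n)$ and $a_n=\|v_{n+1}\|/\|v_n\|$. Use orthonormal bases whose first vectors are $v_n/\|v_n\|$. Then $B_n$ is upper triangular, with diagonal entries of moduli $a_n$ and $a_n^{-1}$. So $c_{n+1}\ge a_n^2c_n-e^{2\Lambda}$. Dividing by $\|v_{n+1}\|^2$ and summing gives $c_n\|v_n\|^{-2}\ge c_0-e^{2\Lambda}Q\ge c_0/2$. Finally, $\|v_n\|^2\ge1/Q$.
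\end{proof}

\section{Proof of the main result}

We now prove Theorem~\ref{t:A}. Divide each $A_k(x)$, each $A(x)$ and each holonomy by the square root of the modulus of its determinant. This preserves the hypotheses, and it shifts the exponents by amounts that converge. So we may assume that all determinants have modulus $1$. Then $\lambda_-=-\lambda_+\le0$. Fix $\Lambda\ge1$ with $\|A_k(x)\|\le e^\Lambda$ for all $k$ and $x$.

Write $\lambda_k=\lambda_+(f_k,A_k)$ and $\lambda=\lambda_+(f,A)$. By subadditivity, $\limsup\lambda_k\le\lambda$. Suppose that the theorem fails. After passing to a subsequence,
\[
\lambda_k\to\lambda'\qquad\text{with}\qquad0\le\lambda'<\lambda .
\]
Let $E=E^+\oplus E^-$ be the Oseledets splitting of $A$, and let $m^\pm$ be the lift of $\mu$ to the graph of $E^\pm$ in $P$.

\subsection{Continuity of the Oseledets splitting}
This step is essentially known \cite{AV,LMY1}. We give the argument in the form we need. Let $\Leb_x$ be the probability measure on the fiber $P_x$ that is invariant under linear isometries. Every linear isomorphism $B\colon E_x\to E_y$ satisfies
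\begin{equation}\label{e:leb}
B_*\Leb_x\le(\|B\|\,\|B^{-1}\|)^2\Leb_y .
\end{equation}
So $\int\Leb_x\,d\mu(x)$ satisfies \eqref{e:quasi} for all $k$, with one constant. Let $m_k$ be a limit point of the Ces\`aro averages of its iterates under $F_k$. It is $F_k$-invariant and projects to $\mu$. Passing to a subsequence, we may assume $m_k\to m$. Then $m$ is $F$-invariant and projects to $\mu$. By (P2) and the convergence of the holonomies, \eqref{e:transport} passes to both weak limits for continuous $G$. Hence $m$ satisfies \eqref{e:transport} for all Borel $G\ge0$.

Let $\Phi_k(x,[v])=\log(\|A_k(x)v\|/\|v\|)$, and define $\Phi$ in the same way from $A$. The average of $\log\|Bv\|$ over unit vectors $v$ differs from $\log\|B\|$ by a bounded amount. It follows that $\int\Phi_k\,dm_k=\lambda_k$. The Birkhoff average of $\Phi_k$ is at most $\lim\frac1n\log\|A^n_k(x)\|$, and the two functions have the same integral. So they agree almost everywhere. In particular,
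\begin{equation}\label{e:nonneg}
\lim_{n\to\infty}\frac1n\sum_{j<n}\Phi_k\circ F_k^j\ge0\qquad m_k\text{-almost everywhere.}
\end{equation}
Every $F$-invariant probability measure that projects to $\mu$ is a convex combination of $m^+$ and $m^-$ (see \cite{V} or \cite{LMY1}). Since $\int\Phi\,dm=\lambda'<\lambda$, we have
\[
m=(1-b)m^++b\,m^-\qquad\text{with }b>0 .
\]

\begin{lemma}\label{l:diagonal}
After a change on a null set, $E^+$ and $E^-$ are continuous and everywhere transverse. They are invariant under $A$ and under all the holonomies.
\end{lemma}

\begin{proof}
The line $E^-$ consists of the vectors that decay exponentially in forward time, and holonomies along plaques are bounded. So $E^-$ is essentially $s$-invariant. Similarly, $E^+$ is essentially $u$-invariant.

Let $N\subset P$ be the complement of the two graphs, so that $m(N)=0$. Applying \eqref{e:transport} to $G(z,z')=\one_N(z')$ shows that $\sigma^u_z(N)=0$ for $m$-almost every $z$. Since $b>0$, we get $H^u_{xy}E^-_x\in\{E^+_y,E^-_y\}$ for $\mu$-almost every $x$ and $\sigma^u_x$-almost every $y$. The first value is taken by $H^u_{xy}E^+_x$. Hence the set
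\[
M_1=\{x:\ H^u_{xy}E^-_x=E^-_y\text{ for }\sigma^u_x\text{-almost every }y\}
\]
has full measure. If $x,x'\in M_1$ are at leaf distance less than $\rho$, then their plaques overlap in positive volume, and so $H^u_{xx'}E^-_x=E^-_{x'}$. By absolute continuity, $M_1$ is dense in the unstable leaf of almost every point. In such a leaf, any two points of $M_1$ are joined by a chain of nearby points of $M_1$. Thus $E^-$ is essentially $u$-invariant.

The inverse cocycles satisfy the same hypotheses and have the same exponents. The argument applied to them shows that $E^+$ is essentially $s$-invariant. Proposition~\ref{p:ASV} now gives continuous sections that are invariant under the holonomies. They are $A$-invariant by continuity. They are transverse at some point, and hence at every point by accessibility.
\end{proof}

\subsection{Orbit segments that go from $E^+$ to $E^-$}

\begin{proposition}\label{p:cross}
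There are $\delta>0$, $Q\ge1$ and positive numbers $\eta_k\to0$ with the following property for all large $k$. Given Borel sets $M^+,M^-\subset M$ of measure at least $1-\delta$, there are $x_0\in M$, a unit vector $v_0\in E_{x_0}$ and $T\ge1$ such that $x_n=f_k^n(x_0)$ and $v_n=A_k^n(x_0)v_0$ satisfy:
\begin{itemize}
\item[(a)] $x_0\in M^+$ and $x_T\in M^-$;
\item[(b)] $\angle(v_0,E^+_{x_0})\le\eta_k$ and $\angle(v_T,E^-_{x_T})\le\eta_k$;
\item[(c)] $\sum_{n=0}^T\|v_n\|^{-2}\le Q$ and $\sum_{n=0}^T\|v_T\|^2\|v_n\|^{-2}\le Q$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\delta=b\lambda/(12\Lambda)$. Write $\Phi^N=\sum_{j<N}\Phi\circ F^j$, and define $\Phi^N_k$ similarly. Fix $N$ so that $m^+\{\Phi^N\le0\}<\delta$ and $m^-\{\Phi^N\ge0\}<\delta$. For all small $\eta>0$, the open set
\[
\{z:\Phi^N(z)>\eta,\ \angle(z,E^+)<\eta\}\ \cup\ \{z:\Phi^N(z)<-\eta,\ \angle(F^Nz,E^-)<\eta\}
\]
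has $m$-measure greater than $1-\delta$. So does its $m_k$-measure, for large $k$. Since $F_k\to F$ and $\Phi_k\to\Phi$ uniformly, a diagonal argument gives $\eta_k\to0$ such that, with $m_k$-probability greater than $1-\delta$, one of the following holds:
\[
\Phi_k^N(z)>0\text{ and }\angle(z,E^+)\le\eta_k,\qquad\text{or}\qquad\Phi_k^N(z)<0\text{ and }\angle(F_k^Nz,E^-)\le\eta_k .
\]
Call $z$ \emph{good} if one of these holds, $z$ lies over $M^+$, and $F_k^Nz$ lies over $M^-$. The set $\mathcal B$ of the remaining points has $m_k(\mathcal B)\le3\delta$.

Write $t^-=\max\{-t,0\}$. Then
\[
\int(\Phi_k^N)^-dm_k\longrightarrow\int(\Phi^N)^-dm\ge-b\int\Phi^Ndm^-=b\lambda N .
\]
So for large $k$, whatever the sets $M^\pm$, the function $(\Phi^N_k)^--\Lambda N\one_{\mathcal B}$ has $m_k$-integral greater than $b\lambda N/2$. By the ergodic theorem for $F_k^N$, there is a point $z$ that satisfies \eqref{e:nonneg} and at which the Birkhoff average of this function exceeds $b\lambda N/2$. Put $s_h=\sum_{n<hN}\Phi_k(F_k^nz)$. Then $|s_{h+1}-s_h|\le\Lambda N$, and $\max_{h\le U}s_h^-=o(U)$ as $U\to\infty$.

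Fix a large integer $U$. An \emph{excursion} is a triple $(y,i,j)$, with $y\in\R$ and integers $0\le i<j-1<U$, such that
\[
s_i<y,\qquad s_j<y,\qquad s_h>y\quad\text{for }i<h<j .
\]
We measure sets of excursions by Lebesgue measure in the level $y$ and counting measure in $(i,j)$. Let $y$ differ from all the $s_h$. Each step with $s_h>y>s_{h+1}$ and $h<U$ is the last step of an excursion at level $y$, unless it is the first passage below $y$ and $y<0$. So the excursions have total measure at least
\[
\sum_{h<U}(s_{h+1}-s_h)^--\max_{h\le U}s_h^- .
\]
Call an excursion good if $F_k^{iN}z$ and $F_k^{(j-1)N}z$ are good. A point $F_k^{hN}z\in\mathcal B$ spoils at most one excursion at each level, and only at levels between $s_h$ and $s_{h+1}$. By the choice of $z$, the good excursions therefore have measure at least $b\lambda NU/2$ when $U$ is large.

Give an excursion the weight $W=\sum_{i<h<j}e^{-2(s_h-y)}$. At a given level, each $h$ is interior to at most one excursion. Hence the integral of $W$ over all excursions is at most
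\[
\sum_{0<h<U}\int_{-\infty}^{s_h}e^{-2(s_h-y)}\,dy\le\frac U2 .
\]
So some good excursion has $W\le2/(b\lambda N)$. Let $(x_0,[v_0])=F_k^{iN}z$ and $T=(j-i)N$. The first step of the excursion goes up and the last goes down, so (a) and (b) hold.

For $0\le n\le T$, the number $s_i+\log\|v_n\|$ is within $\Lambda N$ of some $s_h$ with $i<h<j$, and each $h$ need be used at most $3N$ times. Since $s_i,s_j<y$, both $\|v_n\|^{-2}$ and $\|v_T\|^2\|v_n\|^{-2}$ are at most $e^{2\Lambda N}e^{-2(s_h-y)}$. So both sums in (c) are at most $6e^{2\Lambda N}/(b\lambda)$.
\end{proof}

\subsection{Segments that are typical in both directions}
Let $\pi^\pm_x$ be the projections of the splitting $E_x=E^+_x\oplus E^-_x$. By Lemma~\ref{l:diagonal} and the convergence of the holonomies, there are positive numbers $\varepsilon_k\to0$ with
\[
\|\pi^\mp_yH^{*,k}_{xy}\pi^\pm_x\|\le\varepsilon_k\qquad\text{for all }y\in\cW^*_k(x,\rho).
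\]
Define
\[
B^\pm_{k,x}=\pi^\pm_x+\varepsilon_k\pi^\mp_x,\qquad\tilde m^\pm_{k,x}=(B^\pm_{k,x})_*\Leb_x,\qquad\tilde m^\pm_k=\int\tilde m^\pm_{k,x}\,d\mu(x).
\]
The maps $(B^\pm_{k,y})^{-1}H^{*,k}_{xy}B^\pm_{k,x}$ are uniformly bounded. Interchanging $x$ and $y$ shows that their inverses are too. By \eqref{e:leb}, the measures $\tilde m^\pm_k$ satisfy \eqref{e:quasi} for both holonomies of $A_k$, with a constant $K_1$ independent of $k$. Increase $\eta_k$ so that $\eta_k\ge\sqrt{\varepsilon_k}$. Then, for large $k$, the measure $\tilde m^\pm_{k,x}$ gives mass greater than $1/2$ to the $\eta_k$-neighborhood of $E^\pm_x$.

Next we introduce a coordinate between the two line fields. Set
\[
\ell(x,[v])=\log\frac{\|\pi^+_xv\|}{\|\pi^-_xv\|}\in[-\infty,+\infty],\qquad\psi(x)=\log\frac{\|A(x)|E^+_x\|}{\|A(x)|E^-_x\|}.
\]
Both functions are continuous, $\ell\circ F=\ell+\psi$, and $\int\psi\,d\mu=2\lambda>0$. We write $\|\psi\|$ for the supremum norm. The holonomies of $A$ preserve the splitting. So there is an integer $q$ such that a move of length at most $3\rho$ along a lifted leaf of $A$ changes $\ell$ by at most $q-4$.

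For an integer $L\ge1$, let $\tau_L$ be the nearest point projection of $[-\infty,+\infty]$ onto $[-2L,2L]$, and let $\ell_L=\tau_L\circ\ell$. This is a continuous real function on the compact space $P$. Therefore, for fixed $L$, the following hold for all large $k$:
\begin{itemize}
\item[(L1)] $\ell_L=\pm2L$ within distance $\eta_k$ of $E^\pm$;
\item[(L2)] $|\ell_L(z)-\ell_L(z')|\le1$ if $z$ and $z'$ are in one fiber and $\angle(z,z')\le8Q\eta_k$;
\item[(L3)] a move of length at most $3\rho$ along a lifted leaf of $A_k$ changes $\ell_L$ by at most $q-3$;
\item[(L4)] $|\ell_L\circ F_k-\tau_L\circ(\ell+\psi)|\le1/L$ on $P$.
\end{itemize}
Choose integers $L_k\to\infty$ so slowly that these hold with $L=L_k$ for all large $k$.

A \emph{test} is a tuple $(*,c,\varphi,\varphi',j)$, where $c>0$ is rational, $j\in\Z$, and $\varphi,\varphi'\in\mathcal D$ form a $c$-pair along $\cW^*$ for $f$. There are countably many tests. Put $K=16K_0K_1$.

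\begin{lemma}\label{l:typical}
For each large $k$ there is an orbit segment $z_0,\dots,z_T$ of $F_k$, with base points $x_n$ and heights $t_n=\ell_{L_k}(z_n)$, such that $t_0=2L_k$ and $t_T=-2L_k$. Moreover, for every test,
\begin{equation}\label{e:test}
\sum_{n:\,|t_n-j|\le L_k+1}\varphi(x_n)\ \le\ Kc\sum_{n:\,|t_n-j|\le L_k+q}\varphi'(x_n)+O(1)
\end{equation}
as $k\to\infty$. The term $O(1)$ depends on the test.
\end{lemma}

\begin{proof}
Number the tests by $e=1,2,\dots$. For every $k$ such that $(\varphi,\varphi')$ is a $c$-pair for $f_k$, apply Lemma~\ref{l:count}(b) to the $e$-th test with
\[
\varepsilon=2^{-e-1}\delta,\qquad S=\{|\ell_{L_k}-j|\le L_k+2\}.
\]
Use $F_k$ and $\tilde m_k^+$ if $*=u$, and use $F_k^{-1}$ and $\tilde m^-_k$ if $*=s$. The constant $t$ does not depend on $k$. By (L3), we have $S'\subset\{|\ell_{L_k}-j|\le L_k+q-1\}$.

Let $\mathcal E^+_k$ and $\mathcal E_k^-$ be the unions of the exceptional sets for $*=u$ and for $*=s$, respectively. Then $\tilde m^\pm_k(\mathcal E^\pm_k)\le\delta/2$. So the sets
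\[
M^\pm=\{x:\tilde m^\pm_{k,x}(\mathcal E^\pm_k)\le1/2\}
\]
have measure at least $1-\delta$. Apply Proposition~\ref{p:cross} to them, and let $z_n=(x_n,[v_n])$. The values of $t_0$ and $t_T$ are given by (L1).

Since $x_0\in M^+$, there is a point $w^+\notin\mathcal E_k^+$ over $x_0$ within $\eta_k$ of $E^+$. Likewise, there is a point $w^-\notin\mathcal E^-_k$ over $x_T$ within $\eta_k$ of $E^-$. Apply Lemma~\ref{l:shadow} forward from time $0$ and backward from time $T$. It shows that both $F_k^nw^+$ and $F_k^{n-T}w^-$ are within $8Q\eta_k$ of $z_n$, for $0\le n\le T$. These points lie over $x_n$, and by (L2) their values of $\ell_{L_k}$ are within $1$ of $t_n$. The inequality of Lemma~\ref{l:count}(b), for $w^+$ if $*=u$ and for $w^-$ if $*=s$, now gives \eqref{e:test}.
\end{proof}

From now on, $x_n$, $t_n$ and $T$ refer to these segments, so they depend on $k$. By (L4), we always have $|t_{n+1}-t_n|\le\|\psi\|+1$. For large $k$ we also have
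\begin{equation}\label{e:step}
|t_{n+1}-t_n-\psi(x_n)|\le1/L_k\qquad\text{if }\min\{|t_n|,|t_{n+1}|\}\le3L_k/2 .
\end{equation}

\subsection{Convergence of occupation measures}
Define measures on $M\times\R$ by
\[
\Omega_k=\sum_{n=0}^T\ \sum_{i=-L_k}^{L_k}\delta_{(x_n,\,t_n+i)} .
\]
The sum over $i$ ensures that the masses tend to infinity, so that the term $O(1)$ in \eqref{e:test} will be negligible.

Let $I$ be a compact interval with integer endpoints, and let $I^p$ denote its closed $p$-neighborhood. The left side of \eqref{e:test} is at least $\Omega_k(\varphi\otimes\one_{[j,j+1)})$. The sum on the right side is at most $\Omega_k(\varphi'\otimes\one_{[j-q,j+q]})$. Sum over $j\in I\cap\Z$ and put $K'=(2q+1)K$. We obtain
\begin{equation}\label{e:occupation}
\Omega_k(\varphi\otimes\one_I)\le K'c\,\Omega_k(\varphi'\otimes\one_{I^q})+O(1)
\end{equation}
for every $c$-pair $(\varphi,\varphi')$ of members of $\mathcal D$ with $c$ rational, along either foliation.

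\begin{lemma}\label{l:finite}
There is a compact interval $I_0$ such that $Z_k:=\Omega_k(M\times I_0)$ tends to infinity and $\Omega_k(M\times I)=O(Z_k)$ for every bounded interval $I$.
\end{lemma}

\begin{proof}
Let $n_0$ be given by (P4) for $\rho'=\rho/2$. Let $I_0=[-j_0,j_0]$, where $j_0=n_0q+\|\psi\|+4$. For each $|i|\le L_k$, the sequence $t_n+i$ goes from at least $L_k$ to at most $-L_k$, in steps of size at most $\|\psi\|+1$. So it visits $I_0$, and $Z_k\ge2L_k+1$.

It suffices to treat $I=[j,j+1]$ with $j\in\Z$. We first show that, for every nonempty open set $O\subset M$, there is $C$ with
\begin{equation}\label{e:harnack}
\Omega_k(M\times I)\le C\,\Omega_k(O\times I^{n_0q})+O(1).
\end{equation}
Given $y_0\in M$, take a chain $y_0,\dots,y_{n_0}$ as in (P4) that ends in $O$, and let $O_{n_0}=O$. Suppose that $O_{i+1}$ is an open neighborhood of $y_{i+1}$. Then $\sigma^*_{y_i}(O_{i+1})>0$ for the appropriate $*$. By (P2), a small closed ball $X_i$ about $y_i$ forms a $c$-pair with $O_{i+1}$ for some $c$. Put $O_i=\inter X_i$ and continue. Applying Lemma~\ref{l:pairs} and \eqref{e:occupation} at each of the $n_0$ steps, we bound $\Omega_k(O_0\times I)$ by an expression of the required form. Finitely many of the sets $O_0$ cover $M$, which proves \eqref{e:harnack}.

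Let $\psi^{(l)}$, $l\in\Z$, be the Birkhoff sums of $\psi$ under $f$. Thus $\psi^{(0)}=0$ and $\psi^{(l+1)}=\psi^{(l)}+\psi\circ f^l$. Since $\int\psi\,d\mu>0$, there is a point $p$ with $\psi^{(l)}(p)\to\pm\infty$ as $l\to\pm\infty$. Choose $l$ with $|j+\psi^{(l)}(p)|\le\|\psi\|$. Let $O$ be a neighborhood of $p$ on which $|\psi^{(l)}-\psi^{(l)}(p)|<1$.

Suppose that $k$ is large and $(x_n,t_n+i)\in O\times I^{n_0q}$, with $|i|\le L_k$. Then $|t_n|\le L_k+O(1)$. As $|t_0|=|t_T|=2L_k$ and the steps are bounded, we have $0\le n+l\le T$. By \eqref{e:step} and the convergence $f_k\to f$, we have $|t_{n+l}-t_n-\psi^{(l)}(x_n)|\le1$. Hence $t_{n+l}+i\in I_0$. The map $(n,i)\mapsto(n+l,i)$ is injective, so $\Omega_k(O\times I^{n_0q})\le Z_k$. The lemma follows from \eqref{e:harnack}.
\end{proof}

After passing to a subsequence, $\Omega_k/Z_k$ converges, against compactly supported continuous functions, to a locally finite measure $\Omega$ on $M\times\R$. It is nonzero, because $\Omega(M\times I_0)\ge1$. Define
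\[
\hat F(x,t)=(f(x),t+\psi(x)),\qquad\chi(x,t)=h(t+\psi(x))-h(t),
\]
where $h(t)=\min\{1,\max\{0,t\}\}$. The function $\chi$ is continuous and has compact support. Its integral measures the upward flux of $\Omega$.

\begin{proposition}\label{p:limit}
The measure $\Omega$ has the following properties:
\begin{itemize}
\item[(a)] it is $\hat F$-invariant;
\item[(b)] $\int\chi\,d\Omega\le0$;
\item[(c)] $\Omega(X\times\R)=0$ whenever $\mu(X)=0$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $g$ be continuous with compact support. For large $k$, the indices $n=0$ and $n=T$ contribute nothing to $\Omega_k(g)$ or to $\Omega_k(g\circ\hat F)$. So
\[
\Omega_k(g\circ\hat F)-\Omega_k(g)=\sum_{n<T}\sum_{|i|\le L_k}\big[g(f(x_n),t_n+i+\psi(x_n))-g(x_{n+1},t_{n+1}+i)\big].
\]
A term vanishes unless $t_n+i$ lies in a fixed bounded interval. By Lemma~\ref{l:finite}, there are $O(Z_k)$ remaining terms. They tend to zero uniformly, by \eqref{e:step} and because $f_k\to f$. This proves (a).

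In the same way,
\[
\Omega_k(\chi)=\sum_{|i|\le L_k}\sum_{n<T}\big[h(t_{n+1}+i)-h(t_n+i)\big]+o(Z_k).
\]
Each inner sum equals $h(-2L_k+i)-h(2L_k+i)=-1$. This proves (b).

For (c), let $(X,Y)$ be a $c$-pair along either foliation, and take $\varphi,\varphi'$ from Lemma~\ref{l:pairs}. By \eqref{e:occupation} and the fact that $Z_k\to\infty$,
\begin{align*}
\Omega(X\times I)&\le\liminf_{k}\frac{\Omega_k(\varphi\otimes\one_{I^1})}{Z_k}\\
&\le K'c\limsup_k\frac{\Omega_k(\varphi'\otimes\one_{I^{q+1}})}{Z_k}\le K'c\,\Omega(Y\times I^{q+1}).
\end{align*}
So the measures $\omega_i(X)=\Omega\big(X\times[-i(q+1),i(q+1)]\big)$ satisfy the hypothesis of Proposition~\ref{p:ac}. They are therefore absolutely continuous.
\end{proof}

\subsection{Conclusion of the proof}
Since $\mu$ is ergodic and $\int\psi\,d\mu>0$, we have $\psi^{(n)}(x)\to\pm\infty$ as $n\to\pm\infty$ for $\mu$-almost every $x$. By Proposition~\ref{p:limit}(c), the same holds for $\Omega$-almost every $(x,t)$. The $\hat F$-orbit of such a point meets the set
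\[
\mathcal F=\{(x,t):\ t\ge0\text{ and }t+\psi^{(n)}(x)<0\text{ for all }n<0\}
\]
exactly once. So the sets $\hat F^n(\mathcal F)$, $n\in\Z$, partition $M\times\R$ up to an $\Omega$-null set. As $\Omega$ is nonzero and invariant, $\Omega(\mathcal F)>0$. Along such an orbit, the sum of $\chi$ telescopes to $h(+\infty)-h(-\infty)=1$. Since $\chi$ is $\Omega$-integrable,
\[
\int\chi\,d\Omega=\int_{\mathcal F}\sum_{n\in\Z}\chi\circ\hat F^n\,d\Omega=\Omega(\mathcal F)>0 .
\]
This contradicts Proposition~\ref{p:limit}(b), and Theorem~\ref{t:A} is proved. \qed

\section{Examples}

It remains to check that the two families of cocycles from the introduction satisfy the hypothesis of Theorem~\ref{t:A}.

\subsection{Proof of Theorem~\ref{t:B}}
We recall the construction of holonomies from \cite[Section~3]{ASV}, keeping track of uniformity. The fiber bunching inequality is strict. So there are $\theta<1$ and $\rho'>0$ such that $\|A_k(y)^{-1}\|\,\|A_k(x)\|\,\nu(x)^\alpha\le\theta$ whenever $d(x,y)\le\rho'$ and $k$ is large. Decreasing $\rho'$, we may also assume that $f_k$ contracts $\cW^s_k(x,\rho')$ by the factor $\nu(x)$. For $y\in\cW^s_k(x,\rho')$, let $H_n=A_k^n(y)^{-1}A_k^n(x)$. The bound on the H\"older norms gives
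\[
\|H_{n+1}-H_n\|\le C\,\|A_k^n(y)^{-1}\|\,\|A_k^n(x)\|\,d(f_k^nx,f_k^ny)^\alpha\le C\theta^n,
\]
with $C$ independent of $k$. The same estimate holds for $(f,A)$.

Hence $H^{s,k}_{xy}=\lim_nH_n$ exists, and the convergence is uniform in $x$, $y$ and $k$. By equivariance, the limit exists for all pairs in a leaf, uniformly for pairs at bounded leaf distance. It defines a stable holonomy. Each $H_n$ depends continuously on the points, the map and the cocycle. So these holonomies converge to those of $A$. Unstable holonomies are treated in the same way, and Theorem~\ref{t:A} applies. \qed

\subsection{Proof of Theorem~\ref{t:C}}
We use a theorem of Saghin \cite{S}. Let $0<\theta<1$, and let $f$ be a $C^{1+\theta}$ partially hyperbolic diffeomorphism that is $\theta$-bunched, as is the case if $\max\{\nu,\hn\}^\theta<\gamma\hg$. Then the cocycle $Df|E^c$ has continuous invariant stable and unstable holonomies, and they depend continuously on the points and on the map in the $C^{1+\theta}$ topology. For the maps considered in the conjectures of \cite{LMY1}, this is also proved in \cite[Section~3]{LMY2}.

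A center-bunched map is $\theta$-bunched for $\theta$ close to $1$. By interpolation, tame convergence implies convergence in the $C^{1+\theta}$ topology. The bundles $E^c_k$ converge uniformly to $E^c$, so orthogonal projection identifies them with $E=E^c$ for large $k$. This identification does not change the exponents. It turns the $Df_k|E^c_k$ into cocycles with holonomies on $E$ that converge to $Df|E^c$, and Theorem~\ref{t:A} applies. \qed

\end{document}
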